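\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\newcommand{\defi}[1]{{\bf\upshape\sffamily #1}}
\newcommand{\kk}{\mathbf k}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbf P}
\newcommand{\oo}{\otimes}
\newcommand{\lra}{\longrightarrow}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\fP}{\mathfrak P}
\newcommand{\cG}{\check G}
\newcommand{\cB}{\check B}
\newcommand{\cT}{\check T}
\newcommand{\cU}{\check U}
\newcommand{\ca}{\check\alpha}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\re}{Re}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
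\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Topological Borel--Weil--Bott Theorem for $\GL_n$}
\newtheorem*{thmB}{Topological Borel--Weil--Bott Theorem in All Types}
\newtheorem*{thmC}{Extension Groups between Weyl Modules}
\newtheorem*{thmD}{Folding Inequality}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{A topological Borel--Weil--Bott theorem over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a topological formula for the cohomology of all line bundles on flag varieties, in all characteristics. For $\GL_n$ over any commutative ring, each weight space of each cohomology group is a singular homology group of an explicit complex variety of polynomial matrices, relative to a level set of a function. For any simply connected group in characteristic $p$, it is a mod $p$ homology group of a space of based rational curves on the Langlands dual flag variety, relative to a Milnor fibre. The same spaces compute the stable cohomology of Raicu and VandeBogert for every weight, and all integral extension groups between Weyl modules. As an application, we compare the cohomology of line bundles for two groups related by folding.
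\end{abstract}

\maketitle

\section{Introduction}

Let $Fl_n$ be the variety of complete flags in $\kk^n$, and let $\mc O(\lambda)$ be the equivariant line bundle attached to $\lambda\in\Z^n$. In characteristic zero its cohomology is given by the Borel--Weil--Bott theorem. In characteristic $p$, describing it is a long-standing problem; see the survey \cite{And3}. The classical results that hold in every rank are Kempf's vanishing theorem, and Andersen's theorems on $H^1$ and on strong linkage \cite{And1,And2}. The characters of all cohomology groups are known for $Fl_3$ \cite{Don2} and, by recent work of Kyomuhangi, Marangone, Raicu and Reed, for the point--hyperplane incidence correspondence \cite{KMRR}. Raicu and VandeBogert \cite{RV1} proved that cohomology stabilizes as $n\to\infty$, and computed the limit for weights coming from hooks and two-column partitions.

Other homological invariants that depend on the characteristic are understood through topology. Demazure's formula for line bundles on toric varieties and Hochster's formula for monomial ideals express each multigraded piece as the homology of an explicit space. We prove a formula of this kind for flag varieties, with no restriction on the group, the weight, the cohomological degree or the characteristic.

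For an $n\times n$ matrix $A$ over $\C[z]$, let $Q_k$ be its minor on rows and columns $k,\dots,n$. Given $\lambda\in\Z^n$ and a monic polynomial $f$ of degree $|\lambda|=\sum\lambda_i$, let $X_\lambda(f)$ be the complex affine variety of all $A$ such that:
\begin{itemize}
\item $\det A=f$, and $Q_k$ is monic of degree $\lambda_k+\dots+\lambda_n$ for every $k$;
\item replacing row $k$ of $Q_k$ by an earlier row, or column $k$ by an earlier column, gives a minor of smaller degree.
\end{itemize}
Let $R_k$ be the minor obtained from $Q_k$ by replacing row $k$ with row $k-1$, and put
\[\psi(A)=\sum_{k=2}^n\ \lim_{z\to\infty}\frac{zR_k(z)}{Q_k(z)}.\]

\begin{thmA}
Suppose that $\lambda\in\Z^n$ satisfies $\lambda_i\geq i-n$ for all $i$, and that $\mu\in\Z_{\geq0}^n$ has $|\mu|=|\lambda|$. Let $f=(z-1)^{\mu_1}\cdots(z-n)^{\mu_n}$ and $N=2\sum_i(i-1)\lambda_i$. For every commutative ring $\kk$ and every $j$, the $\mu$-weight space of cohomology is
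\begin{equation}\label{eq:A}
H^j\bigl(Fl_n,\mc O(\lambda)\bigr)_\mu\simeq H_{N-j}\bigl(X_\lambda(f),\psi^{-1}(1);\kk\bigr).
\end{equation}
\end{thmA}

Every line bundle satisfies the hypothesis after a twist by a power of the determinant. Under that hypothesis the remaining weight spaces vanish \cite[Theorem~3.1]{RV1}. Appending a zero to $\lambda$ only replaces $A$ by $\operatorname{diag}(A,1)$, so the stabilization of \cite{RV1} appears here as an equality of varieties. In particular, for $|\lambda|=0$ their \defi{stable cohomology} is
\[H^j_{st}(\lambda)\simeq H_{N-j}\bigl(X_\lambda(1),\psi^{-1}(1);\kk\bigr).\]

\begin{example}
For $\lambda=(d-1,1,0,\dots,0)$, the variety $X_\lambda(f)$ is the surface $xy=f(w)$, and $\psi=x$. The level set is a line. The surface is homotopy equivalent to a wedge of $r-1$ two-spheres, where $r$ is the number of non-zero $\mu_i$. This recovers the Kostka number $K_{\lambda,\mu}=r-1$.
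\end{example}

\begin{example}
For $\lambda=(-d,d)$, the variety $X_\lambda(1)$ consists of the rational functions $R/Q$ of degree $d$ that vanish at $\infty$, and $\psi$ is the sum of the finite residues. By Lemma~\ref{lem:half}, we have to compute the compactly supported cohomology of $\{\re\psi\geq0\}$, which we do by projecting to $Q$. If $Q$ has a multiple root, translating $R$ by a suitable nilpotent modulo $Q$ shifts $\psi$, so the fibre contributes nothing. Otherwise the fibre is $\{y\in(\C^\times)^d:\re\sum y_k\geq0\}$, which contributes the sign representation in degree $d$. Hence
\[H^j_{st}(-d,d)\simeq H_{d-j}(\mathrm{Br}_d;\kk_{\mathrm{sgn}}).\]
The formula of \cite{RV1} for the left side thus matches F.~Cohen's calculation of the homology of braid groups \cite{Coh}.
\end{example}

Now let $G$ be semisimple and simply connected, with weight lattice $X$, simple coroots $\ca_i$, and half-sum of positive roots $\rho$. Let $\cG$ be the Langlands dual complex group, with opposite Borel subgroups $\cB$, $\cB^-$. For $\beta\in X$, let $M_\beta$ be the space of maps $\PP^1\to\cG/\cB^-$ of degree $\beta$ that send $\infty$ to the base point. This is the \defi{monopole space}, or open zastava \cite{FKMM,BDF}. It is empty unless $\beta$ is a sum of simple roots of $G$, in which case it is smooth and affine of dimension $2\operatorname{ht}\beta$. Near $\infty$, such a map is $z\mapsto u(z)\cB^-$ with $u(z)$ in the unipotent radical of $\cB$. Write $u_i(z)$ for the simple root coordinates of $u(z)$. For a tuple of polynomials $\mathbf f=(f_i)$, define
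\[\psi_{\mathbf f}=\sum_i\bigl(\text{coefficient of }z^{-1}\text{ in }f_i(z)u_i(z)\bigr):M_\beta\lra\C.\]
We write $\|\kappa\|$ for the maximum of $\langle\kappa,\ca\rangle$ over all coroots $\ca$.

\begin{thmB}
Let $\kk$ be a field of characteristic $p>0$, let $\lambda,\mu\in X$, and let $q>\|\lambda+\rho\|+\|\mu\|$ be a power of $p$. Put
\[\beta=2(q-1)\rho+\mu-\lambda,\qquad f_i=z^{q-1}(z-1)^{q-1+\langle\mu,\ca_i\rangle}.\]
Then for all $j$ we have
\begin{equation}\label{eq:B}
H^j\bigl(G/B^-,\mc O(\lambda)\bigr)_\mu\simeq H_{2\operatorname{ht}\beta-j}\bigl(M_\beta,\psi_{\mathbf f}^{-1}(1);\kk\bigr).
\end{equation}
\end{thmB}

The same spaces describe the extensions between Weyl modules $\Delta(\nu)$, which were studied over $\Z$ in \cite{AkB} and related to stable cohomology in \cite{RV2}.

\begin{thmC}
Let $\lambda,\nu$ be dominant weights, and put $\beta=\nu-\lambda$ and $f_i=z^{\langle\nu,\ca_i\rangle}$. Over any commutative ring $\kk$,
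\begin{equation}\label{eq:C}
\Ext^j_G\bigl(\Delta(\lambda),\Delta(\nu)\bigr)\simeq H_{2\operatorname{ht}\beta-j}\bigl(M_\beta,\psi_{\mathbf f}^{-1}(1);\kk\bigr).
\end{equation}
\end{thmC}

For instance, for $\SL_2$ and $\lambda=\nu-2$ the pair is $(\C\times\C^\times,\{yw^\nu=1\})$, and the only non-zero integral extension group is $\Ext^1=\Z/\nu\Z$.

Like the formulas of Demazure and Hochster, these theorems do not give closed expressions for the dimensions. They do bring topological methods to bear on them, and we illustrate this with Smith theory. Let $(G,G',p)$ be one of
\[(\SL_{2n},\operatorname{Spin}_{2n+1},2),\quad(\operatorname{Spin}_{2n+2},\operatorname{Sp}_{2n},2),\quad(E_6,F_4,2),\quad(\operatorname{Spin}_8,G_2,3).\]
Then $\cG$ has a pinned automorphism $\sigma$ of order $p$ whose fixed subgroup is dual to $G'$, so that $X^\sigma$ is the weight lattice of $G'$.

\begin{thmD}
Over a field of characteristic $p$, for all $\lambda,\mu\in X^\sigma$,
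\begin{equation}\label{eq:D}
\sum_j\dim H^j\bigl(G'/B'^-,\mc O(\lambda)\bigr)_\mu\leq\sum_j\dim H^j\bigl(G/B^-,\mc O(\lambda)\bigr)_\mu.
\end{equation}
\end{thmD}

All four results come from Theorem~\ref{thm:main}. It holds over $\Z$ in every type, with coefficients in perverse sheaves, and it also determines the $G$-module structure of cohomology (Remark~\ref{rem:module}). Its proof has two parts. We first characterize the cohomology of a Borel subgroup by three simple properties. We then verify these properties for a functor built from the geometric Satake equivalence of Mirkovi\'c and Vilonen \cite{MV}.

The tools come from the geometric Langlands program. A topological description of $H^0$ is already contained in \cite{MV}. The spaces we use are the generalized slices of Braverman, Finkelberg and Nakajima \cite{BFN}, and $\psi_{\mathbf f}$ is the Whittaker term of the Gaiotto--Witten superpotential \cite{BDF}. The closest precursors of Theorem~\ref{thm:main} are the results of Gaitsgory, Raskin and Taylor \cite{Gai,Ras,Tay}. With coefficients of characteristic zero, they relate Whittaker sheaves on zastava spaces to the unipotent radical of $B$ or to its quantum analogue. The functor in Section~\ref{sec:functor} is an integral variant of a construction of Arkhipov, Bezrukavnikov and Ginzburg \cite{AB,ABG}; see also \cite{AR,DT}. Proposition~\ref{prop:CS} is the geometric Casselman--Shalika formula, due to \cite{FGV,NP} in characteristic zero and to \cite{BGMRR,San} for more general coefficients. We include a proof of the form that we need.

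\medskip

\noindent{\bf Organization.} Section~\ref{sec:prelim} fixes notation and characterizes the cohomology of a Borel subgroup. Section~\ref{sec:functor} turns its representations into sheaves on the affine Grassmannian, and Section~\ref{sec:main} proves the main comparison theorem. We deduce \eqref{eq:B}, \eqref{eq:C} and \eqref{eq:D} in Section~\ref{sec:monopoles}, and \eqref{eq:A} in Section~\ref{sec:GLn}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $G$ is a split reductive group over $\Z$ with simply connected derived subgroup. Unless we say otherwise, a \defi{module} is a rational representation that is free of finite rank over $\Z$.

\subsection{Cohomology of a Borel subgroup}

Let $T\subset B$ be a maximal torus and the Borel subgroup with positive roots. Let $X$ be the character lattice, $\alpha_i$ the simple roots, and $P_i\supset B$ the minimal parabolics. Choose $\omega_i\in X$ with $\langle\omega_i,\ca_j\rangle=\delta_{ij}$. We write $\kappa\geq0$ if $\kappa$ is a sum of simple roots, and put $\ell(\kappa)=\sum_{\alpha>0}\langle\kappa,\ca\rangle$. Thus $\ell(\kappa)=2\operatorname{ht}\kappa$ for $\kappa\geq0$.

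We write $\Z_\kappa$ for the rank one $B$-module of weight $\kappa$, and $R\Gamma(\lambda)$ for $R\Gamma(G/B^-,\mc O(\lambda))$. For dominant $\nu$, let $\nabla(\nu)=H^0(G/B^-,\mc O(\nu))$. Its contravariant dual $\nabla(\nu)^\#$ is the Weyl module $\Delta(\nu)$, which is generated by a highest weight vector $v_\nu$. We use the following facts \cite[Chapters II.2, II.4, II.5, II.8]{Jan}, in which $V$ is a $G$-module and $M$ is a $P_i$-module:
\begin{gather}
\RHom_B(\Z_\lambda,V)\simeq\RHom_G(V^\#,R\Gamma(\lambda)),\label{eq:frob}\\
\RHom_B(\Z_\nu,V)\simeq\RHom_G(\Delta(\nu),V)\simeq\RHom_B(\Delta(\nu),V)\quad\text{for dominant }\nu,\label{eq:kempf}\\
H^\bullet(B,M\oo\Z_{\omega_i})=0,\quad H^\bullet(B,\Z)=\Z,\quad H^\bullet(B,\Z_\kappa)=0\ \text{ unless }\kappa\geq0.\label{eq:van}
\end{gather}
Moreover, $\Hom_B(\Z_\gamma,V)=0$ if $\gamma$ is not dominant.

Let $D^b(B)$ be the triangulated subcategory generated by the $\Z_\kappa$ inside the derived category of all rational representations of $B$. It contains every $B$-module. Let $\fP$ be the category of finite direct sums of $B$-modules $\Z_\kappa\oo V$, with $V$ a $G$-module. We regard the decomposition as part of an object, and allow all $B$-linear maps as morphisms.

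\begin{lemma}\label{lem:verdier}
The category $D^b(B)$ is the Verdier quotient of the homotopy category $K^b(\fP)$ by the exact complexes.
\end{lemma}

\begin{proof}
Since $\fP$ contains the $\Z_\kappa$, we only need to prove full faithfulness. Since $\fP$ is closed under duals and tensor products, it suffices to show for $P\in K^b(\fP)$ that
\[\varinjlim_{P\to Q}H^j(Q^B)\lra H^j(B,P)\]
is bijective, where the filtered colimit runs over quasi-isomorphisms in $K^b(\fP)$. Consider the spectral sequence $H^r(H^s(B,Q^\bullet))\Rightarrow H^{r+s}(B,P)$. It is enough to show that a class in $H^s(B,Q^r)$ with $s>0$ dies under some quasi-isomorphism $Q\to Q'$.

Restriction of sections to the big cell exhibits $\operatorname{ind}_T^B\Z$ as the filtered union of the modules $E=\Z_{-\gamma}\oo\nabla(\gamma)$, for $\gamma$ dominant. As $(\operatorname{ind}_T^B\Z)\oo Q^r$ has no higher cohomology, our class dies in $H^s(B,E\oo Q^r)$ for some $E$. The invariant vector $1\in E$ is part of a basis, so the Koszul complex $0\to\Z\to E\to\bigwedge^2E\to\cdots$ is exact. Its terms lie in $\fP$, and we take $Q'=(E\to\bigwedge^2E\to\cdots)\oo Q$.
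\end{proof}

Fix a Euclidean norm $|\cdot|$ on $X\oo\mathbb R$ that is invariant under the Weyl group. It is used only in this subsection.

\begin{lemma}\label{lem:devissage}
\begin{enumerate}
\item Every $P_i$-module is a quotient of a module $\Z_\chi\oo V$, where $V$ is a $G$-module and $\langle\chi,\ca_i\rangle=0$. It also embeds in such a module with free cokernel.
\item If $\langle\kappa,\ca_i\rangle>0$, there is a $P_i$-module $M$ such that $M\oo\Z_{\omega_i}$ has the weight $\kappa$ with multiplicity one, and all its other weights have smaller norm.
\item For dominant $\nu$, the module $\Delta(\nu)/\Z_\nu$ lies in the triangulated subcategory $\mc K$ generated by the modules $M\oo\Z_{-\omega_i}$, for all $i$ and all $P_i$-modules $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), the associated bundle on $G/P_i$ is globally generated after a twist by an ample line bundle. This gives the surjection, and the embedding follows by duality.

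For (2), take $M$ to be the Weyl module of highest weight $\kappa-\omega_i$ for the Levi subgroup of $P_i$. The weights of $M\oo\Z_{\omega_i}$ are $\kappa-k\alpha_i$ for $0\leq k<\langle\kappa,\ca_i\rangle$.

For (3), let $\mc G$ be the triangulated subcategory generated by the $G$-modules. We show by induction on $|\kappa|$ that $\Z_\kappa$ lies in the subcategory generated by $\mc K$ and $\mc G$. For non-dominant $\kappa$ this follows from the dual of (2). For dominant $\kappa$ we use $\Delta(\kappa)$, whose other weights are either shorter than $\kappa$, or non-dominant of the same length.

By \eqref{eq:van} we have $\RHom_B(\mc K,\mc G)=0$. Hence $Q=\Delta(\nu)/\Z_\nu$ fits into a triangle $Q'\to Q\to Q''$ with $Q'\in\mc K$ and $Q''\in\mc G$. By \eqref{eq:kempf} we also have $\RHom_B(Q,\mc G)=0$. Therefore $\Hom(Q'',Q'')=0$, so $Q\simeq Q'$.
\end{proof}

\begin{proposition}\label{prop:recognition}
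Let $c:D^b(B)\to D(\Z)$ be a triangulated functor such that:
\begin{enumerate}
\item $c(\Z_\kappa\oo V)=0$ whenever $V$ is a $G$-module and $\langle\kappa,\ca_i\rangle=1$ for some $i$;
\item $c(\Z)\simeq\Z$, and $c(\Z_\kappa)=0$ unless $\kappa\geq0$;
\item $H^jc(\Z_\kappa)=0$ for all $\kappa$ and all $j<0$.
\end{enumerate}
Then there are natural isomorphisms $H^j(B,M)\simeq H^jc(M)$ for all $M\in D^b(B)$.
\end{proposition}

\begin{proof}
Evaluation on a generator of $H^0c(\Z)$ gives a morphism of cohomological functors
\[\theta:H^j(B,M)=\Hom(\Z,M[j])\lra H^jc(M).\]
It suffices to show that $\theta$ is bijective on every $\Z_\kappa$.

By (3), $c(M)$ has no cohomology in negative degrees for any $B$-module $M$. If $M$ is a $P_i$-module, then Lemma~\ref{lem:devissage}(1) and hypothesis (1) give a $P_i$-module $M'$ with
\[H^jc(M\oo\Z_{\omega_i})\simeq H^{j-1}c(M'\oo\Z_{\omega_i})\quad\text{for all }j.\]
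Iterating, we find $c(M\oo\Z_{\omega_i})=0$. By \eqref{eq:van}, $\theta$ is bijective on these modules.

Lemma~\ref{lem:devissage}(2) and induction on $|\kappa|$ now reduce us to antidominant $\kappa$. The only antidominant $\kappa\geq0$ is $\kappa=0$, so we conclude by (2) and \eqref{eq:van}.
\end{proof}

\subsection{The affine Grassmannian}

Let $\cG\supset\cB\supset\cT$ be the complex groups dual to $G\supset B\supset T$. Thus $X$ is the cocharacter lattice of $\cT$, and the $\ca_i$ are the simple roots of $\cG$. Let $\cU$, $\cU^-$ be the unipotent radicals of $\cB$, $\cB^-$, and fix simple root subgroups $x_{\pm i}$. Sheaves are taken in the classical topology with coefficients in $\Z$, and all functors are derived.

Put $O=\C[[t]]$, $K=\C((t))$ and $\Gr=\cG(K)/\cG(O)$. Let $I\subset\cG(O)$ be the preimage of $\cB$. We consider the orbits
\[\Gr^\kappa=\cG(O)\,t^\kappa,\qquad\Gr_\kappa=I\,t^\kappa,\qquad\Sigma_\kappa=\cU(K)\,t^\kappa.\]
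For dominant $\kappa$, the orbit $\Gr_\kappa=\cU(O)\,t^\kappa$ is an affine space of dimension $\ell(\kappa)$, and it is open in $\Gr^\kappa$. We write $D_I(\Gr)$ for the bounded constructible equivariant derived category, $*$ for convolution, and $H(-)$ for total hypercohomology. We use the following results of \cite{MV}.
\begin{enumerate}
\item[(S1)] There is a tensor equivalence $V\mapsto\mc S_V$ from representations of $G$ on finitely generated abelian groups to $\cG(O)$-equivariant perverse sheaves on $\Gr$. It satisfies $H(\mc S_V)=V$ and $R\Gamma_c(\Sigma_\mu,\mc S_V)=V_\mu[-\ell(\mu)]$. Conversely, an equivariant complex is perverse if $R\Gamma_c(\Sigma_\mu,-)$ is concentrated in degree $\ell(\mu)$ for all $\mu$.
\item[(S2)] For dominant $\nu$, we have $\dim(\Sigma_\mu\cap\Gr^\nu)\leq\ell(\mu+\nu)/2$.
\item[(S3)] If $j$ is the inclusion of $\Gr^\nu$, then $\mc S_{\Delta(\nu)}={}^pH^0(j_!\Z[\ell(\nu)])$, and $\mc S_{\nabla(\nu)}$ is its Verdier dual.
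\end{enumerate}

For $w$ in the extended affine Weyl group, let $\mc T_w$ be the extension by zero of the constant perverse sheaf on $IwI/I$. We have $\mc T_w*\mc T_{w'}\simeq\mc T_{ww'}$ when lengths add. Each $\mc T_w$ is invertible, and its inverse is the $*$-extension from $Iw^{-1}I/I$. The \defi{Wakimoto sheaves} are
\[\mc J_{\gamma-\gamma'}=\mc T_{t^{\gamma'}}^{-1}*\mc T_{t^\gamma}\quad\text{for dominant }\gamma,\gamma'.\]
They satisfy $\mc J_\kappa*\mc J_{\kappa'}\simeq\mc J_{\kappa+\kappa'}$; see \cite{AB}, and \cite[Chapter~4]{AR} for general coefficients. We put
\[\mc L_\kappa=\mc J_\kappa*\mc S_\Z\in D_I(\Gr).\]
For dominant $\kappa$, this is the extension by zero of $\Z_{\Gr_\kappa}[\ell(\kappa)]$.

\subsection{Cohomology of half-spaces}

For a variety $Z$ with a regular function $\psi$, we write $Z^+=\{\re\psi\geq0\}$, and we denote the dualizing complex of $Z$ by $\mathbb D_Z$.

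\begin{lemma}\label{lem:half}
\begin{enumerate}
\item If $\psi_!\mc A$ has constant cohomology sheaves, then $R\Gamma_c(\{\re\psi\geq a\},\mc A)=0$ for every real $a$.
\item If $\psi$ is homogeneous of non-zero degree for an action of $\C^\times$ on $Z$, then $H_c^{-k}(Z^+,\mathbb D_Z)\simeq H_k(Z,\psi^{-1}(1))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) holds because a closed half-plane has no compactly supported cohomology. In (2), the left side is $H_k(Z,\{\re\psi<0\})$. The action retracts $\{\re\psi<0\}$ onto $\psi^{-1}(-1)$, and it carries $\psi^{-1}(-1)$ to $\psi^{-1}(1)$.
\end{proof}

Whenever we use (2), the action is conjugation by the cocharacter $2\rho$ of $\cT$.

\section{From $B$-modules to sheaves}\label{sec:functor}

The aim of this section is to construct the following functor. The method is that of the Pl\"ucker relations in \cite{AB,ABG}.

\begin{theorem}\label{thm:functor}
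There is a triangulated functor $F:D^b(B)\to D_I(\Gr)$ such that $F(\Z_\kappa\oo V)=\mc L_\kappa*\mc S_V$, naturally in the $G$-module $V$.
\end{theorem}

We control morphisms through their effect on hypercohomology. For dominant $\kappa$, convolution with $\mc J_\kappa$ is integration over an affine space. This gives isomorphisms
\begin{equation}\label{eq:twist}
H(\mc J_\kappa*\mc A)\simeq H(\mc A)[-\ell(\kappa)],
\end{equation}
natural in $\mc A\in D_I(\Gr)$, first for dominant $\kappa$ and then for all $\kappa$. In particular $H(\mc L_\kappa)$ is free of rank one, and we fix a generator $e_\kappa$.

\begin{lemma}\label{lem:fusion}
There are graded isomorphisms $H(\mc A*\mc S_V)\simeq H(\mc A)\oo V$. They are natural in $\mc A\in D_I(\Gr)$ and in the $G$-module $V$, and associative with respect to tensor products of $G$-modules.
\end{lemma}

\begin{proof}
This is the fusion argument of \cite[Lemma~6.1]{MV}, with the first factor kept at the origin. Consider the family over $x\in\mathbb A^1$ that parametrizes a modification of the trivial bundle at $0$ followed by a modification at $x$. It carries the twisted product of $\mc A$ and $\mc S_V$, which is locally $\mc A\boxtimes\Z_{\mathbb A^1}\boxtimes\mc S_V$ and has proper support over $\mathbb A^1$. Its cohomology along the fibres is therefore constant. At $x=0$ it is $H(\mc A*\mc S_V)$, and at $x\neq0$ it is $H(\mc A)\oo H(\mc S_V)$. For $\mc A=\mc S_{V'}$ this is the definition of the tensor structure on $H$. The same family with two moving points gives associativity.
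\end{proof}

\begin{lemma}\label{lem:stalks}
Fix a $G$-module $V$, and let $\kappa$ be sufficiently dominant. Then $\mc L_\kappa*\mc S_V$ restricts to the constant sheaf $V_\mu[\ell(\kappa+\mu)]$ on $\Gr_{\kappa+\mu}$ for each weight $\mu$ of $V$, and it has no other non-zero stalks. In particular it is perverse.
\end{lemma}

\begin{proof}
Let $Z$ be the support of $\mc S_V$. It meets only finitely many $\Sigma_\mu$, and for large $\kappa$ we have $t^\kappa(\Sigma_\mu\cap Z)\subset\cU(O)\,t^{\kappa+\mu}=\Gr_{\kappa+\mu}$. The convolution map $\Gr_\kappa\times Z\to\Gr$ therefore lands in the union of these cells, and the preimage of $\Gr_{\kappa+\mu}$ is $\Gr_\kappa\times(\Sigma_\mu\cap Z)$. By (S1),
\[R\Gamma_c(\Gr_{\kappa+\mu},\mc L_\kappa*\mc S_V)=V_\mu[-\ell(\kappa+\mu)].\]
This determines the restriction to the cell, which is constant by equivariance. So $\mc L_\kappa*\mc S_V$ is an iterated extension of sheaves $\mc L_{\kappa+\mu}$. These are perverse because the cells are affine.
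\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:functor}]
We first define $F$ on $\fP$. Suppose that $\gamma=\kappa-\kappa'$ is dominant, and that all weights of the $G$-module $W$ are $\leq\gamma$. Then $\mc S_W$ is supported on the closure of $\Gr_\gamma$, so
\begin{equation}\label{eq:top}
\Hom(\mc L_\kappa,\mc L_{\kappa'}*\mc S_W)\simeq\Hom(\mc L_\gamma,\mc S_W)=W_\gamma.
\end{equation}
Here $W_\gamma$ is the top graded piece of $H(\mc S_W)$. By \eqref{eq:twist} and Lemma~\ref{lem:fusion}, a morphism in \eqref{eq:top} is determined by the image of $e_\kappa$ in hypercohomology, and this image can be any element of $e_{\kappa'}\oo W_\gamma$. Let
\[b_{\kappa,\kappa'}:\mc L_\kappa\lra\mc L_{\kappa'}*\mc S_{\Delta(\gamma)}\]
be the morphism that sends $e_\kappa$ to $e_{\kappa'}\oo v_\gamma$.

A $B$-linear map $\phi:\Z_\kappa\oo V\to\Z_{\kappa'}\oo V'$ is zero unless $\gamma=\kappa-\kappa'$ is dominant. In that case, by \eqref{eq:kempf}, it equals $\tilde\phi(v_\gamma\oo-)$ for a unique $G$-linear map $\tilde\phi:\Delta(\gamma)\oo V\to V'$. We put
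\[F(\phi)=(\mc L_{\kappa'}*\mc S_{\tilde\phi})\circ(b_{\kappa,\kappa'}*\mc S_V).\]
Suppose that $\gamma'=\kappa'-\kappa''$ is also dominant, and let $\iota:\Delta(\gamma'+\gamma)\to\Delta(\gamma')\oo\Delta(\gamma)$ send $v_{\gamma'+\gamma}$ to $v_{\gamma'}\oo v_\gamma$. Compatibility of $F$ with composition reduces to the identity
\[(b_{\kappa',\kappa''}*\mc S_{\Delta(\gamma)})\circ b_{\kappa,\kappa'}=(\mc L_{\kappa''}*\mc S_\iota)\circ b_{\kappa,\kappa''}.\]
It holds because both sides send $e_\kappa$ to $e_{\kappa''}\oo v_{\gamma'}\oo v_\gamma$. So $F$ is an additive functor on $\fP$. By Lemma~\ref{lem:fusion}, $H\circ F$ is the forgetful functor to abelian groups.

By Lemma~\ref{lem:stalks}, any finitely many objects $F(P)$ become perverse after applying a suitable equivalence $\mc J_\gamma*(-)$. There are thus no negative extensions between them. Hence $F$ extends to a triangulated realization functor $K^b(\fP)\to D_I(\Gr)$; see \cite[Section~2.5]{AMRW}. By Lemma~\ref{lem:verdier}, it remains to show that this functor kills every exact complex $P^\bullet$.

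Choose $\gamma$ so that Lemma~\ref{lem:stalks} applies to each $\mc A^k=\mc J_\gamma*F(P^k)$. Filter $\Gr$ by the dimension of $I$-orbits. An $r$-dimensional cell contributes to $H(\mc A^k)$ only in degree $r$, and the parity of $\ell(\kappa)$ is constant on each component of $\Gr$. The spectral sequence therefore degenerates and gives natural isomorphisms
\[H^r(\Gr,\mc A^k)=\bigoplus_{\ell(\kappa)=r}H^r_c(\Gr_\kappa,\mc A^k).\]
The complex $H(\mc A^\bullet)\simeq P^\bullet$ is exact, hence so is each of its summands $H^{\ell(\kappa)}_c(\Gr_\kappa,\mc A^\bullet)$. This summand is the complex formed by the only non-zero stalk cohomology groups of the $\mc A^k$ at $t^\kappa$. All stalks of $\mc J_\gamma*F(P^\bullet)$ therefore vanish, and $F(P^\bullet)=0$.
\end{proof}

\section{The comparison theorem}\label{sec:main}

In this section we express the cohomology of $B$ through generalized slices. We take $t=z^{-1}$, and write $L_1=\ker(L(O)\to L)$ for an algebraic group $L$. Let $\psi:\cU(K)\to\C$ be the homomorphism that adds up the coefficients of $z^{-1}$ in the simple root coordinates. It vanishes on $\cU[z]$.

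Fix distinct points $a_1,\dots,a_m\in\C$, and put $R=\C[z,\prod_k(z-a_k)^{-1}]$. Following \cite[Section~2]{BFN}, we define
\[\mc W_\lambda=\bigl(\cU_1\cT_1z^\lambda\cU_1^-\bigr)\cap\cG(R),\]
and we regard $\psi$ as a function on $\mc W_\lambda$ through the first factor. Expansion in the local coordinate $z-a_k$ gives a map $p_k:\mc W_\lambda\to\Gr$. Bounding all the $p_k$ by Schubert varieties cuts out an affine scheme of finite type, and
\begin{equation}\label{eq:zastava}
\mc W_{-\beta}\cap\cG[z]\simeq M_\beta,\qquad g\longmapsto\bigl(z\mapsto g(z)\cB^-\bigr);
\end{equation}
see loc.\ cit. For $\mc A_1,\dots,\mc A_m\in D_I(\Gr)$, we put
\[\Phi_\lambda(\mc A_1,\dots,\mc A_m)=R\Gamma_c\bigl(\mc W_\lambda^+,\,p_1^*\mc A_1\oo\cdots\oo p_m^*\mc A_m\bigr)[-\ell(\lambda)].\]

\begin{theorem}\label{thm:main}
For all $\lambda\in X$ and all $G$-modules $V_1,\dots,V_m$ there are isomorphisms, natural in the $V_k$,
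\[\Ext^j_B(\Z_\lambda,V_1\oo\cdots\oo V_m)\simeq H^j\Phi_\lambda(\mc S_{V_1},\dots,\mc S_{V_m}).\]
\end{theorem}

The main step is to show that the right sides, for all $\lambda$ at once, are values of a single triangulated functor.

\begin{proposition}\label{prop:c}
There is a triangulated functor $\Phi:D_I(\Gr)\to D(\Z)$ with natural isomorphisms
\[\Phi(\mc L_{-\lambda}*\mc S_{V_1\oo\cdots\oo V_m})\simeq\Phi_\lambda(\mc S_{V_1},\dots,\mc S_{V_m}).\]
\end{proposition}

\subsection{Bundles on the projective line}

Consider the stacks
\[\pi:\Bun'=I\backslash\cG(K)/\cG[z]\lra\Bun=\cG(O)\backslash\cG(K)/\cG[z]\]
of $\cG$-bundles on $\PP^1$, with and without a flag at $\infty$. Convolution on the left acts by modifications at $\infty$. For $a\in\PP^1$, let $\mathsf H_{V,a}$ be the Hecke functor that integrates over modifications at $a$ against $\mc S_V$. On $\Bun$ we have $\mathsf H_{V,\infty}=\mc S_V*(-)$. For $a\neq\infty$, the modifications are $y\mapsto yg$ with $g$ regular on $\C\setminus\{a\}$. In that case $\mathsf H_{V,a}$ also acts on $\Bun'$, and it commutes with $\pi^*$ and with convolution at $\infty$.

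The next lemma is an elementary case of the local constancy of Hecke functors \cite{NY}.

\begin{lemma}\label{lem:hecke}
On constructible complexes on $\Bun$ we have $\mathsf H_{V,a}\simeq\mathsf H_{V,\infty}$, naturally in $V$.
\end{lemma}

\begin{proof}
Choose a subgroup $\mathbb G_a\subset\SL_2$ with an element $s$ that carries $a$ to $\infty$. Then $s^*$ intertwines the two Hecke functors, so it suffices to show that $s^*\simeq\operatorname{id}$.

By Grothendieck's theorem, every $\cG$-bundle on $\PP^1$ is induced from $\mc O(1)$ by a cocharacter, so it is $\SL_2$-homogeneous. For the action map $\operatorname{act}:\mathbb G_a\times\Bun\to\Bun$, any complex $\operatorname{act}^*\mc A$ is therefore constant along the fibres of the projection $\operatorname{pr}$ to $\Bun$. These fibres are contractible, so $\operatorname{pr}^*\operatorname{pr}_*\operatorname{act}^*\mc A\to\operatorname{act}^*\mc A$ is an isomorphism \cite[Proposition~2.7.8]{KS}. Restricting to the identity and to $s$ gives $s^*\mc A\simeq\mc A$, naturally in $\mc A$.
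\end{proof}

Let $I^-=I\cap\cB^-(K)=\cT(O)\cU_1^-$, so that $I=\cU(O)\,I^-$. For $\kappa\in X$, consider
\[\varepsilon_\kappa:\mc E_\kappa=I^-\backslash z^\kappa\cT(O)\cU^-(K)/\cT\cU^-[z]\lra\Bun'.\]
The source is the stack of $\cB^-$-bundles of a fixed degree with a reduction to $\cT$ at $\infty$, and $\varepsilon_\kappa$ is representable of finite type. The \defi{Eisenstein sheaves} are $\Eis_\kappa=\varepsilon_{\kappa!}\Z[-\ell(\kappa)]$. Let $\mathbf 1$ be the extension by zero of the constant sheaf on the open locus of trivial bundles in $\Bun$.

\begin{lemma}\label{lem:eis}
For all $\kappa\in X$ we have $\mc J_{-\kappa}*\pi^*\mathbf 1\simeq\Eis_\kappa[2\dim\cU]$.
\end{lemma}

\begin{proof}
A $\cB^-$-bundle of degree zero is trivial, so $\mc E_0=\mathrm{pt}/\cT$. It maps to the trivial locus $\mathrm{pt}/\cB\subset\Bun'$ with fibre the affine space $\cU$. This proves the case $\kappa=0$.

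It remains to show that $\mc J_\gamma*\Eis_\kappa\simeq\Eis_{\kappa-\gamma}$ for dominant $\gamma$. Up to the shift $[\ell(\gamma)]$, the functor $\mc J_\gamma*(-)$ is given by the correspondence
\[(I\cap t^{-\gamma}It^\gamma)\backslash\cG(K)/\cG[z],\]
with pullback along $y\mapsto y$ and $!$-pushforward along $y\mapsto t^\gamma y$. Since $\cU(O)\subset t^{-\gamma}It^\gamma$, the group $I^-$ acts transitively on $(I\cap t^{-\gamma}It^\gamma)\backslash I$, with stabilizer $t^{-\gamma}I^-t^\gamma$. The fibre product of the correspondence with $\mc E_\kappa$ is therefore
\[t^{-\gamma}I^-t^\gamma\backslash z^\kappa\cT(O)\cU^-(K)/\cT\cU^-[z].\]
Multiplication by $t^\gamma=z^{-\gamma}$ identifies it with $\mc E_{\kappa-\gamma}$, and we conclude by base change.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:c}]
Let $U'=z^{-2\rho}\cU(O)z^{2\rho}$. Its simple root coordinates lie in $z^{-2}O$, so $\psi$ descends to the finite dimensional affine space $Y=\cU[z]\backslash\cU(K)/U'$. Let $\eta:Y\to\Bun'$ send $u$ to $z^{2\rho}u^{-1}$. We define
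\[\Phi(\mc A)=R\Gamma_c\bigl(Y^+,\eta^*(\mc J_{-2\rho}*\mc A*\mathbf 1)\bigr)[\ell(2\rho)-2\dim\cU].\]
For $\mc A=\mc L_{-\lambda}*\mc S_{V_1\oo\cdots\oo V_m}$, Lemmas~\ref{lem:hecke} and~\ref{lem:eis} give
\[\Phi(\mc A)\simeq R\Gamma_c\bigl(Y^+,\eta^*\mathsf H_{V_1,a_1}\cdots\mathsf H_{V_m,a_m}(\varepsilon_{\lambda+2\rho})_!\Z\bigr)[-\ell(\lambda)].\]
By base change, this is computed on the fibre product of $Y$, the stack of modifications at the $a_k$, and $\mc E_{\lambda+2\rho}$. That fibre product consists of the pairs $(uU',g)$, with $g\in\cG(R)$ and
\[z^{2\rho}u^{-1}g\in I\,z^{\lambda+2\rho}\cT(O)\cU^-(K),\]
modulo $\cU[z]$ on the left and $\cT\cU^-[z]$ on the right. Since $I=\cU(O)I^-$, the condition says that
\[g\in uU'\cdot z^\lambda\cT(O)\cdot\cU^-(K).\]
In particular $uU'$ is determined by the Gauss decomposition of $g$. We have unique factorizations
\[\cU(K)=\cU[z]\,\cU_1,\qquad\cT(O)=\cT_1\cT,\qquad\cU^-(K)=\cU_1^-\,\cU^-[z].\]
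The two groups therefore act freely, and each orbit meets $\mc W_\lambda$ exactly once. So the fibre product is $\mc W_\lambda$. Under this identification the function on $Y$ pulls back to $\psi$, and the kernel of the Hecke functors pulls back to $\bigotimes_kp_k^*\mc S_{V_k}$.
\end{proof}

\subsection{Verifying the three properties}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:functor} and Proposition~\ref{prop:c}, it suffices to check that $c=\Phi\circ F$ satisfies the hypotheses of Proposition~\ref{prop:recognition}.

By \eqref{eq:zastava} and Lemma~\ref{lem:half}(2), we have
\[H^jc(\Z_\kappa)=H_c^{j+\ell(\kappa)}(M_\kappa^+,\Z)=H_{\ell(\kappa)-j}(M_\kappa,\psi^{-1}(1)).\]
Hypothesis (2) holds because $M_\kappa$ is empty unless $\kappa\geq0$, and $M_0$ is a point at which $\psi=0$. For (3), note that $M_\kappa$ is smooth and affine of dimension $\ell(\kappa)$. Since $\psi$ is homogeneous, $\psi^{-1}(1)$ is empty or is a smooth affine hypersurface. By the Andreotti--Frankel theorem, the pair has no homology in degrees above $\ell(\kappa)$.

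For (1), we must show that $\Phi_\lambda(\mc S_V)=0$ when $\langle\lambda,\ca_i\rangle=-1$. Write $g\in\mc W_\lambda$ as $g=u\,d\,x_{-i}(h)\,v$. Here $u\in\cU_1$, $d\in\cT_1z^\lambda$, $h\in tO$, and $v\in L_1$, where $L\subset\cU^-$ is the unipotent radical of the minimal parabolic attached to $i$. For $s\in\C$, a calculation in $\SL_2$ gives
\[x_{-i}(h)\,x_i(s)=x_i\Bigl(\frac s{1+hs}\Bigr)\cdot(1+hs)^{-\alpha_i}\cdot x_{-i}\Bigl(\frac h{1+hs}\Bigr).\]
Now $x_i(s)$ normalizes $L_1$, and $\ca_i(d)\in t+t^2O$. It follows that $g\,x_i(s)$ lies in $\mc W_\lambda$, with first factor $u\cdot x_i\bigl(\ca_i(d)s/(1+hs)\bigr)$. Therefore
\[\psi(g\,x_i(s))=\psi(g)+s,\qquad p_1(g\,x_i(s))=p_1(g).\]
So $\mc W_\lambda\simeq\C\times\psi^{-1}(0)$, and $p_1^*\mc S_V$ is pulled back from the second factor. The vanishing follows from Lemma~\ref{lem:half}(1).
\end{proof}

\begin{remark}\label{rem:module}
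The regular representation $\Z[G]$ is a filtered union of $G\times G$-modules. The group $\Ext^j_B(\Z_\lambda,\Z[G])=R^j\operatorname{ind}_B^G\Z_{-\lambda}$ is $H^j(G/B^-,\mc O(\lambda))$, twisted by the Chevalley involution. By naturality, Theorem~\ref{thm:main} identifies it with $H^j\Phi_\lambda(\mc S_{\Z[G]})$ as a representation of $G$, which acts through the second factor.
\end{remark}

\section{Monopole spaces}\label{sec:monopoles}

We now show that for Weyl modules, the perverse coefficients in Theorem~\ref{thm:main} can be replaced by constant ones.

\begin{theorem}\label{thm:monopoles}
Let $\lambda\in X$, and let $\nu_1,\dots,\nu_m$ be dominant. Put $\beta=\sum_k\nu_k-\lambda$ and $f_i=\prod_k(z-a_k)^{\langle\nu_k,\ca_i\rangle}$. Over any commutative ring $\kk$,
\[\Ext_B^j\bigl(\kk_\lambda,\Delta(\nu_1)\oo\cdots\oo\Delta(\nu_m)\bigr)\simeq H_{\ell(\beta)-j}\bigl(M_\beta,\psi_{\mathbf f}^{-1}(1);\kk\bigr).\]
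\end{theorem}

In view of \eqref{eq:kempf}, the case where $m=1$ and $\lambda$ is dominant is \eqref{eq:C}.

\subsection{The Casselman--Shalika formula}

In this subsection $t$ is an abstract local coordinate, which will later be $z-a_k$. Let $\chi:\cU(K)\to\C$ add up the coefficients of $t^{-1}$ in the simple root coordinates. It descends to
\[\widetilde\Sigma_\mu=\cU(K)/\bigl(\cU(O)\cap t^\mu\cU(O)t^{-\mu}\bigr),\]
which is a bundle of finite dimensional affine spaces over $\Sigma_\mu$. For a constructible complex $\mc A$ on $\Gr$, let $w_\mu(\mc A)=\chi_!(\mc A|_{\widetilde\Sigma_\mu})$. We call $\mc A$ \defi{degenerate} if every $w_\mu(\mc A)$ has constant cohomology sheaves on $\C$. Degenerate complexes are closed under shifts, cones and summands.

\begin{proposition}\label{prop:CS}
For dominant $\nu$, the cone of $b_{\nu,0}:\mc L_\nu\to\mc S_{\Delta(\nu)}$ is degenerate.
\end{proposition}

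\begin{proof}
The cone is $F(\Delta(\nu)/\Z_\nu)$. By Lemma~\ref{lem:devissage}(3), it suffices to show that $F(M\oo\Z_{-\omega_i})$ is degenerate for every $P_i$-module $M$.

{\bf Step 1.} We show that $\mc A=\mc J_\kappa*\mc S_V$ is degenerate when $\langle\kappa,\ca_i\rangle=-1$. Let $y=t^{-\omega_i}s_i$, where $s_i$ is the simple reflection. Inspecting root subgroups, we find that
\[yIy^{-1}\cap\cU^-(K)\subset I,\qquad U_y:=yIy^{-1}\cap\cU(K)\subset\ker\chi,\]
and that $yIy^{-1}I/I=U_y/(U_y\cap I)$ is an affine space of dimension $\ell(\omega_i)-1$. Hence $\mc J_{\omega_i}\simeq\mc T_{s_i}*\mc T_{y^{-1}}$. Moreover, the translate $y\cdot(\mc T_{y^{-1}}*\mc A)$ is the $!$-average of $\mc A$ over this affine space. As $U_y$ preserves $\chi$, the averaging changes each $w_\mu$ only by a shift. So it suffices to show that $y\cdot\mc A'$ is degenerate, where
\[\mc A'=\mc T_{y^{-1}}*\mc A=\mc T_{s_i}^{-1}*\mc J_{\kappa+\omega_i}*\mc S_V.\]

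Let $I_i=I\cup Is_iI$, and let $\mc C$ be the constant sheaf on $I_i/I\simeq\PP^1$. If $\gamma$ is dominant and $\langle\gamma,\ca_i\rangle=0$, then $\mc C*\mc J_\gamma\simeq\mc J_\gamma*\mc C$. Indeed, both are the shifted extension by zero of the constant sheaf on $I_it^\gamma I/I=It^\gamma I_i/I$. Taking differences, we see that $\mc C$ commutes with $\mc J_{\kappa+\omega_i}$. We also have $\mc C*\mc S_V\simeq\mc S_V\oplus\mc S_V[-2]$ and $\mc T_{s_i}^{-1}*\mc C\simeq\mc C[1]$. Thus $\mc A'$ is a summand of $\mc C*\mc J_{\kappa+\omega_i}*\mc S_V[1]$, which is $I_i$-equivariant. The translate of the latter by $y$ is equivariant for $x_i(\C t^{-1})\subset yI_iy^{-1}$. This subgroup acts on $\chi$ by translations, so the translate is degenerate.

{\bf Step 2.} We show that for each $\mu$ there is a constant $c_\mu$ such that $w_\mu(F(M))$ lies in degrees $\leq c_\mu$ for every $B$-module $M$. It suffices to treat $F(\Z_\kappa)=\mc L_\kappa$. Convolution with $\mc T_w^{-1}$ is a $*$-pushforward along an affine morphism, so it is right exact for the perverse $t$-structure. Hence every $\mc L_\kappa$ lies in perverse degrees $\leq0$. An $I$-orbit in $\Gr^\nu$ has dimension at least $\ell(\nu)-\dim\cU$, so the stalks of $\mc L_\kappa$ along $\Gr^\nu$ lie in degrees $\leq\dim\cU-\ell(\nu)$. The bound now follows from (S2).

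{\bf Step 3.} Let $M$ be a $P_i$-module. By Lemma~\ref{lem:devissage}(1), for each $r$ there is an exact sequence of $B$-modules
\[0\lra M_r\lra E_{r-1}\lra\cdots\lra E_0\lra M\oo\Z_{-\omega_i}\lra0,\]
in which every $F(E_k)$ is covered by Step 1. By Step 2, the cohomology sheaves of $w_\mu(F(M\oo\Z_{-\omega_i}))$ agree with those of $w_\mu(F(E_\bullet))$ in degrees $>c_\mu-r+1$, so they are constant there. Letting $r\to\infty$ completes the proof.
\end{proof}

\subsection{Reduction to the open stratum}

For $\underline\mu=(\mu_1,\dots,\mu_m)\in X^m$, let $\mc W_\lambda(\underline\mu)=\bigcap_kp_k^{-1}(\Sigma_{\mu_k})$. These sets stratify $\mc W_\lambda$.

\begin{lemma}\label{lem:strata}
Put $\beta=\sum_k\mu_k-\lambda$ and $f_i=\prod_k(z-a_k)^{\langle\mu_k,\ca_i\rangle}$. There is an isomorphism
\[\mc W_\lambda(\underline\mu)\simeq M_\beta\times\bigl(\cU(O)\backslash\cU(K)\bigr)^m,\qquad g\longmapsto(h,n_1,\dots,n_m),\]
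such that $p_k(g)\in\cU(O)\,n_kt^{\mu_k}$ and $\psi(g)=\psi_{\mathbf f}(h)+\sum_k\chi(n_k)$.
\end{lemma}

\begin{proof}
Let $\zeta=\prod_k(z-a_k)^{\mu_k}\in\cT(R)$. The group $\cU(R)$ acts transitively on $\prod_k\Sigma_{\mu_k}$, so we can write $g=n\zeta h$ with $n\in\cU(R)$ and $h\in\cG[z]$. The element $h$ is unique up to left multiplication by $\cU[z]$. Exactly one choice lies in $\mc W_{-\beta}$, and hence in $M_\beta$. Conversely, given $h\in M_\beta$, each coset in $\cU[z]\backslash\cU(R)$ contains exactly one $n$ with $n\zeta h\in\mc W_\lambda$. Expansion at the points $a_k$ identifies this set of cosets with $(\cU(O)\backslash\cU(K))^m$.

If $u$ is the first factor of $h$, then the first factor of $g$ is $n\cdot\zeta u\zeta^{-1}$. We have $\psi(\zeta u\zeta^{-1})=\psi_{\mathbf f}(h)$, and $\psi(n)=\sum_k\chi(n_k)$ by the residue theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:monopoles}]
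We first show that $\Phi_\lambda(\mc A_1,\dots,\mc A_m)=0$ if some $\mc A_k$ is degenerate. It suffices to do so on each stratum $\mc W_\lambda(\underline\mu)$, where we project away the coordinate $n_k$. The fibres of the half-space are the sets $\{\re\chi(n_k)\geq a\}$. The pushforward under $\chi$ of the complex $n_k\mapsto\mc A_k(n_kt^{\mu_k})$ is a shift of $w_{\mu_k}(\mc A_k)$, because both can be computed after pulling back along bundles of affine spaces to a common quotient of $\cU(K)$. By Lemma~\ref{lem:half}(1), the fibres contribute nothing.

By Proposition~\ref{prop:CS}, we may therefore replace each $\mc S_{\Delta(\nu_k)}$ in Theorem~\ref{thm:main} by $\mc L_{\nu_k}$. Since $\nu_k$ is dominant, the condition $n_kt^{\nu_k}\in\Gr_{\nu_k}$ means that $n_k\in\cU(O)$. Lemma~\ref{lem:strata} then gives
\begin{equation}\label{eq:open}
\bigcap_kp_k^{-1}(\Gr_{\nu_k})\simeq M_\beta,\qquad\text{with }\psi=\psi_{\mathbf f}.
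\end{equation}
So $H^j\Phi_\lambda(\mc L_{\nu_1},\dots,\mc L_{\nu_m})=H_c^{j+\ell(\beta)}(M_\beta^+,\Z)$, and Lemma~\ref{lem:half}(2) proves the theorem for $\kk=\Z$.

For general $\kk$, each side is the cohomology of a complex of free abelian groups tensored with $\kk$. Such a complex is determined up to homotopy by its integral cohomology, so the result follows.
\end{proof}

\subsection{Weight spaces in characteristic $p$}

In this subsection $G$ is semisimple, and representations are taken over a field $\kk$ of characteristic $p$.

\begin{proof}[Proof of \eqref{eq:B}]
Let $\St=\Delta((q-1)\rho)=\nabla((q-1)\rho)$ be the Steinberg module. We apply Theorem~\ref{thm:monopoles} with $\nu_1=(q-1)\rho$ at $a_1=0$, and $\nu_2=(q-1)\rho+\mu$ at $a_2=1$. By \eqref{eq:frob}, the right side of \eqref{eq:B} is $\Ext^j_G(\St\oo\nabla(\nu_2),R\Gamma(\lambda))$. By the hypercohomology spectral sequence, it suffices to show for each cohomology module $M$ of $R\Gamma(\lambda)$ that
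\[\Ext_G^\bullet(\St\oo\nabla(\nu_2),M)=\Ext^\bullet_G\bigl(\St,M\oo\Delta((q-1)\rho-w_0\mu)\bigr)\]
is concentrated in degree zero, with dimension $\dim M_\mu$.

By strong linkage \cite{And2}, every weight $\gamma$ of $M$ lies in the convex hull of the Weyl group orbit of $\lambda+\rho$. Hence $\|\gamma-w_0\mu\|<q$, and all the weights $(q-1)\rho+\gamma-w_0\mu$ are dominant. It follows that $M\oo\Delta((q-1)\rho-w_0\mu)$ is filtered by the corresponding Weyl modules, with multiplicities $\dim M_\gamma$.

The modules $\St\oo E^{(r)}$, where $q=p^r$, form a direct factor of the category of $G$-modules, and $E\mapsto\St\oo E^{(r)}$ is an equivalence onto it \cite[II.10.4--5]{Jan}. Weyl modules are indecomposable, so $\Ext^\bullet_G(\St,\Delta(\kappa))=0$ unless $\kappa\in(q-1)\rho+qX$. Also $\Ext^\bullet_G(\St,\St)=\kk$. Thus only $\gamma=w_0\mu$ contributes, and $\dim M_{w_0\mu}=\dim M_\mu$.
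\end{proof}

\begin{proof}[Proof of \eqref{eq:D}]
Choose $q$ large enough for both $G$ and $G'$, which have the same weight $\rho$. The automorphism $\sigma$ acts on $M_\beta$ and preserves $\psi_{\mathbf f}$. By \eqref{eq:zastava} and the uniqueness of the Gauss decomposition, its fixed locus is the space $M_\beta$ for $\cG^\sigma$. On that locus, $\psi_{\mathbf f}$ restricts to the corresponding function for $\cG^\sigma$, with each term multiplied by the size of a $\sigma$-orbit. Conjugation by an element of $\cT^\sigma$ removes these factors. The Smith inequality \cite[Theorem~III.4.1]{Bre} bounds the total mod $p$ homology of the fixed pair by that of the whole pair. By \eqref{eq:B}, this is \eqref{eq:D}.
\end{proof}

\section{Polynomial matrices}\label{sec:GLn}

We conclude with the integral formula \eqref{eq:A}. Here $G=\GL_n$, $\cG=\GL_n(\C)$ and $\omega_1=(1,0,\dots,0)$. The point is that for symmetric powers, the coefficients in Theorem~\ref{thm:main} are dualizing complexes.

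\begin{lemma}\label{lem:sym}
Let $Z_d$ be the closure of $\Gr^{d\omega_1}$. Then $\mc S_{\Sym^d\Z^n}\simeq\mathbb D_{Z_d}[-\dim Z_d]$.
\end{lemma}

\begin{proof}
The variety $Z_d$ parametrizes the sublattices of colength $d$ in $O^n$. By Hermite normal form, it meets $\Sigma_\mu$ exactly when $\mu\in\Z^n_{\geq0}$ and $|\mu|=d$. The intersection is then an affine space of dimension $\ell(d\omega_1+\mu)/2$. By (S1), the complex $\Z_{Z_d}[\dim Z_d]$ is perverse, and it corresponds to a module with the character of $\Delta(d\omega_1)$. Its restriction to the boundary lies in perverse degrees $<0$. By (S3), the natural map from $\mc S_{\Delta(d\omega_1)}$ to it is therefore surjective, and hence an isomorphism. We conclude by Verdier duality.
\end{proof}

Take $m=n$ and $a_k=k$. Expressing the Gauss factors as ratios of minors, we see that $X_\lambda(f)$ is the preimage of $Z=Z_{\mu_1}\times\cdots\times Z_{\mu_n}$ under $p=(p_1,\dots,p_n):\mc W_\lambda\to\Gr^n$, and that the two definitions of $\psi$ agree. The argument for the next lemma is due to Muthiah and Weekes \cite{MW}; see also \cite{Zho}.

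\begin{lemma}\label{lem:smooth}
The morphism from $p^{-1}(Z)$ to the quotient stack of $Z$ by (a finite dimensional quotient of) $I^n$ is smooth. Moreover, $X_\lambda(f)$ is empty or has pure dimension $N$.
\end{lemma}

\begin{proof}
We check the infinitesimal lifting criterion. Let $A'\to A$ be a square-zero extension of Artinian local $\C$-algebras. Let $g$ be an $A$-point of $p^{-1}(Z)$, and let $L\in Z(A')$ lift $p(g)$. Then $L$ defines a bundle on $\mathbb A^1_{A'}$, and $g$ trivializes its restriction to $\mathbb A^1_A$. Lifting this trivialization gives $g'\in\cG(R\oo A')$ that lifts $g$ and satisfies $p(g')=L$.

The big cell is open, so $g'$ has a Gauss decomposition over $A'((t))$. Since $K=\C[z]\oplus tO$, there are $h\in\cB(A'[z])$ and $h'\in\cU^-(A'[z])$, both trivial over $A$, such that $hg'h'\in\mc W_\lambda(A')$. We have $p(hg'h')=hL$, and the expansion of $h$ at each $a_k$ lies in $I$. This proves smoothness.

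It follows that the preimage of the dense orbit $\prod_k\Gr_{\mu_k\omega_1}$ is dense in $X_\lambda(f)$. By \eqref{eq:open} this preimage is $M_{|\lambda|\omega_1-\lambda}$, which has dimension $\ell(|\lambda|\omega_1-\lambda)=N$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:A}]
Let $\Sym^\mu=\bigotimes_k\Sym^{\mu_k}\Z^n$. Its contravariant dual is the corresponding tensor product $D^\mu$ of divided powers. By Lemmas~\ref{lem:sym} and~\ref{lem:smooth},
\[\bigotimes_kp_k^*\mc S_{\Sym^{\mu_k}\Z^n}\simeq\mathbb D_{X_\lambda(f)}[\dim Z-2N].\]
Since $\dim Z-\ell(\lambda)=N$, combining \eqref{eq:frob}, Theorem~\ref{thm:main} and Lemma~\ref{lem:half}(2) gives
\[\Ext^j_G(D^\mu,R\Gamma(\lambda))\simeq\Ext^j_B(\Z_\lambda,\Sym^\mu)\simeq H_{N-j}\bigl(X_\lambda(f),\psi^{-1}(1)\bigr).\]

Evaluation on the canonical vector of weight $\mu$ in $D^\mu$ defines a map
\[\RHom_G(D^\mu,R\Gamma(\lambda))\lra R\Gamma(\lambda)_\mu\]
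of perfect complexes over $\Z$, compatible with base change. To show that it is a quasi-isomorphism, we may pass to an algebraically closed field. There the cohomology of $\mc O(\lambda)$ consists of polynomial representations, by \cite[Theorem~3.1]{RV1} and our hypothesis on $\lambda$. Among polynomial representations, $D^\mu$ is projective and represents the $\mu$-weight space. Extension groups between polynomial representations agree with those computed over $\GL_n$ \cite{Don1}. The map is therefore a quasi-isomorphism, which proves \eqref{eq:A} for $\kk=\Z$. The general case follows as in the proof of Theorem~\ref{thm:monopoles}.
\end{proof}

\end{document}
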